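\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\reals}{\mathbb{R}}
\newcommand{\hol}{\mathcal{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\Ex}{\mathbb{E}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title{Polynomial-time approximation algorithms\\ for the XY, Heisenberg and $O(4)$ ferromagnets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give polynomial-time algorithms for sampling spin configurations of the ferromagnetic $O(N)$ model with $N=2,3,4$, and for estimating its partition function, on any graph and at any positive temperature. This extends to continuous spins the results of Jerrum and Sinclair and of Randall and Wilson for the Ising model. The case $N=2$, where we also allow anisotropy, is solved by ``winding'', in the way that Dyer, Heinrich, Jerrum and M\"uller treated the antiferromagnetic Ising model on line graphs. The cases $N=3,4$ are reduced to $N\le2$ by an isoperimetric inequality, which we derive from rotational symmetry and the FKG inequality.
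\end{abstract}

\section{Introduction}

The $O(N)$ model is the basic lattice model of a magnet whose spins are free to rotate. Each site carries a unit vector in $\reals^N$, and neighbouring vectors prefer to align. The case $N=1$ is the Ising model. The case $N=2$ is the XY model, used to describe superfluids and known for its vortices, and $N=3$ is the classical Heisenberg model. Friedli and Velenik~\cite[\S9]{FV} give an introduction.

Let $\Gamma=(V,E)$ be a simple graph on $n$ vertices with a coupling $J_e\ge0$ on each edge. The inverse temperature is absorbed into the couplings. A \emph{spin configuration} $s$ assigns a point $s_v$ of the unit sphere $S^{N-1}$ to each vertex. The partition function is
\begin{equation}\label{eq:Z}
Z_N(J)=\int e^{H(s)}\,ds,\qquad\text{where}\qquad H(s)=\sum_{uv\in E}J_{uv}\,s_u\cdot s_v,
\end{equation}
and $ds$ is the uniform probability measure on configurations. The \emph{Gibbs distribution} $\mu$ has density $e^{H}/Z_N(J)$. Put $\Lambda=\max\{1,\sum_eJ_e\}$. Throughout, ``polynomial'' means polynomial in $n$ and $\Lambda$, so the inverse temperature is in effect given in unary.

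For $N=1$, approximate computation has long been understood. Jerrum and Sinclair~\cite{JS} gave a Fully Polynomial Randomised Approximation Scheme (FPRAS) for the partition function. This is an algorithm that, with probability at least $\frac34$, is correct to within a factor $1\pm\varepsilon$, and whose running time is also polynomial in $1/\varepsilon$. Their algorithm does not produce spin configurations, and a sampler was supplied six years later by Randall and Wilson~\cite{RW}. We ask whether these two theorems survive when the spins are continuous.

The cluster algorithm of Wolff~\cite{Wolff} and the worm algorithm of Prokof'ev and Svistunov~\cite{PS} work well in practice, but the rigorous sampling results that we know of are confined to special regimes. Bauerschmidt and Bodineau~\cite{BB} proved rapid mixing of Langevin dynamics at high temperature, and Becker and Menegaki~\cite{BM} treated the complete graph. Local dynamics cannot succeed in general. Caputo, Ott and Shapira~\cite{COS} showed that, for the XY model on a cycle, the relaxation time is exponential in the inverse temperature, because the spins can be trapped in a twisted state.

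For counting, the closest results concern matchings and quantum spins. An FPRAS for $N=2$ could be extracted from the permanent algorithm of Jerrum, Sinclair and Vigoda~\cite{JSV}, or from the large-spin limit of the algorithm of Bravyi and Gosset~\cite{BG}. One for $N=3$ may well follow from the recent work of Chen and Liu~\cite{CL} on log-concave polynomials. These routes do not by themselves yield spin configurations, and we know of no such route for $N=4$. As far as we are aware, no polynomial-time sampler for general graphs and temperatures was known for any $N\ge2$. We prove the following.

\begin{theorem}\label{thm:FPRAS}
For $N\in\{2,3,4\}$, the partition function $Z_N(J)$ has an FPRAS, valid for all graphs and all couplings $J\ge0$.
\end{theorem}

\begin{theorem}\label{thm:sampler}
For $N\in\{2,3,4\}$, all graphs and all couplings $J\ge0$, the Gibbs distribution can be sampled to within variation distance $\delta$ in time polynomial in $n$, $\Lambda$ and $\log\delta^{-1}$.
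\end{theorem}

When $N=2$ we can dispense with rotational symmetry. Write $s_v=(\cos\theta_v,\sin\theta_v)$.

\begin{theorem}\label{thm:aniso}
For $N=2$, both theorems remain true when $H$ is replaced by
\begin{equation}\label{eq:aniso}
H(\theta)=\sum_{uv\in E}\big(J_{uv}\cos\theta_u\cos\theta_v+J'_{uv}\sin\theta_u\sin\theta_v\big),\qquad 0\le J'_{uv}\le J_{uv}.
\end{equation}
\end{theorem}

External fields in a common direction are also allowed (Section~\ref{sec:fields}). We do not settle the cases $N\ge5$. They would follow from a well-known conjectured correlation inequality, as explained in Section~\ref{sec:more}.

Since spins are real vectors, we charge unit cost for real arithmetic, elementary functions and draws from (truncated) beta distributions. Rounding to polynomially many bits changes each discrete random choice and each estimate by an exponentially small amount, so Theorem~\ref{thm:FPRAS} also holds in the bit model.

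\section{Overview of the approach}

Our starting point is the method by which Dyer, Heinrich, Jerrum and M\"uller~\cite{DHJM} solved the antiferromagnetic Ising model on line graphs. They rewrite the spin model as a holant, show that its signatures are windable at every arity, and bound the weight of the configurations with two defects. Rapid mixing then comes from the theory of McQuillan~\cite{McQ} and of Huang, Lu and Zhang~\cite{HLZ}. We recall the part of that theory that we need.

A \emph{holant} is a graph with a \emph{signature} $F_v:\{0,1\}^{\deg v}\to\reals_{\ge0}$ at each vertex. A configuration assigns 0 or 1 to each half-edge, and its weight is the product of the values taken by the signatures. An edge is \emph{inconsistent} if its two halves disagree. For $i=0,2$, let $\Omega_i$ be the set of configurations of positive weight with exactly $i$ inconsistent edges, and let $\hol_i$ be their total weight.

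A signature $F$ is \emph{even-windable} if there are numbers $B(\ba,\bb,M)\ge0$, indexed by inputs $\ba,\bb$ and perfect matchings $M$ of the set of positions where $\ba$ and $\bb$ differ, such that
\begin{itemize}
\item[(W1)] $F(\ba)F(\bb)=\sum_MB(\ba,\bb,M)$, and
\item[(W2)] $B(\ba,\bb,M)$ is unchanged when $\ba$ and $\bb$ are both flipped on a pair of $M$.
\end{itemize}

\begin{theorem}[McQuillan {\cite[\S3]{McQ}}; see also \cite{HLZ}]\label{thm:wind}
Consider a holant with $m$ edges whose signatures are all even-windable. Let $\pi$ be the distribution on $\Omega_0\cup\Omega_2$ proportional to weight. The lazy Metropolis chain that flips two half-edges at a time, started at $\omega$, is within variation distance $\delta$ of $\pi$ after a number of steps polynomial in $m$, $\hol_2/\hol_0$, $\log\pi(\omega)^{-1}$ and $\log\delta^{-1}$.
\end{theorem}

In Sections~\ref{sec:holant} and~\ref{sec:wind} we obtain a windable holant from the Fourier expansion of the XY model. In~\cite{DHJM} the holant configurations were themselves the spin configurations. Here they are dual objects, and Section~\ref{sec:decode} shows how to convert them into spins.

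We know of no windable holant for $N\ge3$. In Section~\ref{sec:split} we therefore split each spin into two blocks of at most two coordinates. Once the lengths of the blocks are fixed, what remains is a pair of independent ferromagnets that we can already sample. The lengths are sampled by a random walk. Their distribution satisfies the FKG condition, so it is enough to rule out bottlenecks that are increasing sets. An increasing set is correlated with the average length of the first block. But a global rotation randomises that length, and can be carried out in small steps, so the set must have a large boundary.

\section{The XY model and holants}\label{sec:holant}

In this section and the next two, $H$ is given by~\eqref{eq:aniso}, and integrals over $\theta$ are with respect to the uniform probability measure.

Let $K=\lceil4\Lambda^2\rceil$. Replace each edge $e=uv$ by $K$ parallel \emph{thin edges} $f$, with weights $x_f=J_e/K$ and $x'_f=J'_e/K$. Then $x_f\le\frac14$ and $\sum_fx_f^2\le\frac14$. Define
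\[
z_f=x_f\cos\theta_u\cos\theta_v+x'_f\sin\theta_u\sin\theta_v\qquad\text{and}\qquad\tilde w(\theta)=\prod_f(1+z_f).
\]
We have $\sum_fz_f=H$ and $|z_f|\le x_f$. Since $z-z^2\le\ln(1+z)\le z$ for $|z|\le\frac12$,
\begin{equation}\label{eq:thin}
e^{H-1/4}\le\tilde w\le e^{H}.
\end{equation}

With each thin edge $f=uv$ associate four \emph{links} $\ell=(f,c_u,c_v)$, where $c_u,c_v\in\{+1,-1\}$ are the \emph{charges} of the two ends. Give the link a weight and a phase,
\[
y_\ell=\tfrac14(x_f-c_uc_vx'_f)\ge0,\qquad\chi_\ell=e^{i(c_u\theta_u+c_v\theta_v)}.
\]
Summing over the four links of $f$, we have $\sum_\ell y_\ell\chi_\ell=z_f$ and $\sum_\ell y_\ell=x_f$. A set $D$ of links has weight $y(D)=\prod_{\ell\in D}y_\ell$. Call $D$ \emph{balanced} if its charges sum to zero at every vertex, and \emph{simple} if it contains at most one link of each thin edge. Integrating a product of phases tests for balance, so
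\begin{equation}\label{eq:fourier}
\sum_{D\text{ balanced}}y(D)=\int\prod_\ell(1+y_\ell\chi_\ell)\,d\theta,\qquad
\sum_{D\text{ simple, balanced}}y(D)=\int\tilde w\,d\theta.
\end{equation}
Links come in pairs with equal weights and conjugate phases. Hence the first integrand is positive, and equals $\prod_\ell|1+y_\ell\chi_\ell|$.

The first sum in~\eqref{eq:fourier} is a holant on the incidence graph of vertices and links, which has $m=8K|E|$ edges. An edge of this graph is an end of a link. A positive end takes the value 1 when its link is in $D$, and a negative end takes the value 1 when its link is not in $D$. A vertex $v\in V$ meets $2d$ ends for some $d$, half of them of each charge. It is balanced precisely when $d$ of them take the value 1, so its signature is the indicator $\mathrm{Half}_{2d}$ of this event. The signature of a link $\ell$ is 1 on the input that means ``absent'', $y_\ell$ on the complementary input, and 0 otherwise. Thus $\hol_0$ is the first sum in~\eqref{eq:fourier}.

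\begin{lemma}\label{lem:simple}
We have $\hol_0\le e^{\Lambda+1}$, and the simple sets account for at least half of $\hol_0$.
\end{lemma}
\begin{proof}
Since $|1+y\chi|^2\le\exp(2y\operatorname{Re}\chi+y^2)$ and $\sum_\ell y_\ell^2\le\frac14$, the first integrand in~\eqref{eq:fourier} is at most $e^{H+1/8}$. This gives the first claim, because $H\le\Lambda$. By~\eqref{eq:thin}, the second integrand is at least $e^{-3/8}>\frac12$ times the first.
\end{proof}

\begin{lemma}\label{lem:ratio}
$\hol_2/\hol_0\le8m^2$.
\end{lemma}
\begin{proof}
Fix the two inconsistent edges and the values of their halves. There are $4\binom m2$ ways to do this. The choice determines the states of the links incident with these edges, of which there are at most two, and their signatures are at most~1. The remaining links must have a prescribed total charge $b_v$ at each vertex $v$. With products taken over the remaining links, the total weight is therefore at most
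\[
\int e^{-i\sum_vb_v\theta_v}\prod_\ell(1+y_\ell\chi_\ell)\,d\theta\ \le\ \int\prod_\ell|1+y_\ell\chi_\ell|\,d\theta\ \le\ 4\hol_0 .
\]
The last step holds because each omitted factor has modulus at least $\frac12$.
\end{proof}

\section{Windability}\label{sec:wind}

The signatures of the previous section have unbounded arity, so they must be handled as a family. In the terminology of~\cite{DHJM}, the pinnings of $\mathrm{Half}_{2d}$ give multiples of the last generator of the cone used there. It is just as quick to write down the numbers $B$. The pairing we use goes back to the work of Mihail and Winkler~\cite{MW} on Eulerian orientations.

\begin{lemma}\label{lem:windable}
The link signatures, and the signatures $\mathrm{Half}_{2d}$ for all $d$, are even-windable.
\end{lemma}
\begin{proof}
Let $F$ be a link signature. Then $F(\ba)F(\bb)=0$ unless $\ba$ and $\bb$ are equal or complementary. In those cases there is just one matching $M$, and we put $B(\ba,\bb,M)=F(\ba)F(\bb)$. Flipping the pair of $M$, if there is one, interchanges $\ba$ and $\bb$, so (W2) holds.

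Now let $F=\mathrm{Half}_{2d}$. If $F(\ba)F(\bb)=1$ then, for some $r$, there are $r$ positions with $(a_i,b_i)=(1,0)$ and $r$ with $(a_i,b_i)=(0,1)$. Put $B(\ba,\bb,M)=1/r!$ if $F(\ba)F(\bb)=1$ and every pair of $M$ contains one position of each kind. Otherwise put $B(\ba,\bb,M)=0$. There are $r!$ such matchings, which gives (W1). Flipping a pair of $M$ is an involution that preserves both conditions and the value of $r$, which gives (W2).
\end{proof}

Start the chain of Theorem~\ref{thm:wind} from $D=\emptyset$, which has weight~1. By Lemmas~\ref{lem:simple}--\ref{lem:windable} it mixes in polynomial time. At stationarity, the state is a simple balanced set with probability $\Omega(m^{-2})$. By repeating the run until this happens, we can sample a simple balanced set $D$ with probability proportional to $y(D)$, to within variation distance $\delta$, in time polynomial in $n$, $\Lambda$ and $\log\delta^{-1}$.

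\section{From holant configurations to spins}\label{sec:decode}

We decompose $D$ into circuits, and exchange the charges on each circuit for a choice of coordinate axis. Circuit representations of both kinds are familiar in statistical physics~\cite{BFS,LT,EL}. The last two steps below adapt the couplings of Grimmett and Janson~\cite{GJ} and of Edwards and Sokal~\cite{ES}.

Let $S$ be the set of thin edges used by the simple balanced set $D$, and let $2j_v$ be the degree of $v$ in $S$.

\begin{enumerate}
\item At each vertex $v$, match the $j_v$ positive ends with the $j_v$ negative ends uniformly at random. This partitions $S$ into circuits.
\item Give each circuit $C$ colour 1 or 2, with probabilities proportional to $\prod_{f\in C}x_f$ and $\prod_{f\in C}x'_f$. Let $S_1$ and $S_2$ be the colour classes, and $d_1(v)$ and $d_2(v)$ their degrees at $v$.
\item For each $v$, draw $\varphi_v\in[0,\pi/2]$ with density proportional to $\cos^{d_1(v)}\varphi\,\sin^{d_2(v)}\varphi$. For $f=uv$ put $p_f=x_f\cos\varphi_u\cos\varphi_v$ and $p'_f=x'_f\sin\varphi_u\sin\varphi_v$.
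\item Start with $A_1=S_1$ and $A_2=S_2$. Independently, put each thin edge $f\notin S$ into $A_1$ with probability $p_f$, into $A_2$ with probability $p'_f$, and otherwise into neither.
\item Give each component of $(V,A_1)$ an independent uniform sign, and let $\epsilon_v$ be the sign at $v$. Define $\epsilon'_v$ from $(V,A_2)$ in the same way. Output $s_v=(\epsilon_v\cos\varphi_v,\ \epsilon'_v\sin\varphi_v)$.
\end{enumerate}

\begin{lemma}\label{lem:decode}
If $D$ is chosen among the simple balanced sets with probability proportional to $y(D)$, then the output has density proportional to $\tilde w$.
\end{lemma}
\begin{proof}
Fix $S$ and a pairing $\Pi$ of its ends at each vertex. We sum over the assignments of charges in which paired ends are opposite. Consider a circuit $f_1,\dots,f_r$, and let $c_i$ be the charge at the initial end of $f_i$. The terminal end of $f_i$ then has charge $-c_{i+1}$, with indices taken cyclically. The circuit contributes
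\[
\sum_{c\in\{\pm1\}^r}\ \prod_{i=1}^r\frac{x_{f_i}+c_ic_{i+1}x'_{f_i}}4=2^{-r}\Big(\prod_{i=1}^rx_{f_i}+\prod_{i=1}^rx'_{f_i}\Big).
\]
Step~1 contributes $\prod_v1/j_v!$, and $|S|=\sum_vj_v$. So after step~2, a triple $(S_1,S_2,\Pi)$ in which $\Pi$ respects the colours has probability proportional to
\[
\prod_{f\in S_1}x_f\prod_{f\in S_2}x'_f\prod_v\frac1{2^{j_v}j_v!}.
\]
Given disjoint sets $S_1$ and $S_2$ with all degrees even, there are $(d_1-1)!!\,(d_2-1)!!$ such pairings at a vertex with degrees $d_1$ and $d_2$. For even $d_1,d_2$ with $d_1+d_2=2j$,
\[
\frac{(d_1-1)!!\,(d_2-1)!!}{2^jj!}=\frac2\pi\int_0^{\pi/2}\cos^{d_1}\varphi\,\sin^{d_2}\varphi\,d\varphi .
\]
This is, up to a constant, the normalising factor in step~3. Hence $(S_1,S_2,\varphi)$ has density proportional to $\prod_{f\in S_1}p_f\prod_{f\in S_2}p'_f$. After step~4, the density of $(S_1,S_2,A_1,A_2,\varphi)$ is proportional to
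\[
\prod_{f\in A_1}p_f\prod_{f\in A_2}p'_f\prod_{f\notin A_1\cup A_2}(1-p_f-p'_f),
\]
where $A_1$ and $A_2$ are disjoint and $S_i$ is any even subgraph of $A_i$.

If $(V,A_i)$ has $\kappa_i$ components, then it has $2^{|A_i|-n+\kappa_i}$ even subgraphs. In step~5, each assignment of signs that is constant on its components has probability $2^{-\kappa_i}$. Summing over the $S_i$ and then over the $A_i$, the density of $(\varphi,\epsilon,\epsilon')$ is proportional to
\[
\prod_{f=uv}\big(1-p_f-p'_f+2p_f\one[\epsilon_u=\epsilon_v]+2p'_f\one[\epsilon'_u=\epsilon'_v]\big)
=\prod_{f=uv}\big(1+p_f\epsilon_u\epsilon_v+p'_f\epsilon'_u\epsilon'_v\big)=\tilde w.\qedhere
\]
\end{proof}

Say that a model has a \emph{fast sampler} if it can be sampled to within variation distance $\delta$ in time polynomial in $n$, $\Lambda$ and $\log\delta^{-1}$.

\begin{theorem}\label{thm:base}
The XY model~\eqref{eq:aniso} and the ferromagnetic Ising model have fast samplers.
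\end{theorem}
\begin{proof}
For the XY model, sample $D$ as in Section~\ref{sec:wind} and convert it into spins. Accept the result with probability $e^{H-1/4}/\tilde w$, which lies in $[e^{-1/4},1]$ by~\eqref{eq:thin}. If $D$ is exactly distributed, an accepted configuration has the Gibbs distribution. It suffices to make $O(\log\delta^{-1})$ attempts, each with a correspondingly smaller error in $D$.

The Ising case is known~\cite{JS,RW,GJ}, and follows in the form we need from the same argument. Give each thin edge $f=uv$ a single link, with weight $x_f$ and phase $s_us_v$. The vertex signatures are now indicators of even parity, and are even-windable with $B$ uniform over all matchings. The proof of Lemma~\ref{lem:ratio} applies, with the average over $s\in\{\pm1\}^V$ in place of the integral. Run steps~4 and~5 with $S_1=D$, $S_2=\emptyset$ and $\varphi=0$, and finish with the same rejection step.
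\end{proof}

\section{Three and four components}\label{sec:split}

We return to the isotropic model~\eqref{eq:Z}. Say that $p$ has the \emph{Griffiths property} if every ferromagnetic $O(p)$ model satisfies
\begin{equation}\label{eq:griffiths}
\Ex[s_u\cdot s_v]\ge0\qquad\text{and}\qquad\Cov(s_u\cdot s_v,\ s_{u'}\cdot s_{v'})\ge0
\end{equation}
for all vertices $u,v,u',v'$. This holds for $p=1$ and $p=2$, by the inequalities of Griffiths and Ginibre~\cite{Gin}. The aim of this section is the following reduction.

\begin{theorem}\label{thm:split}
Fix $p,q\ge1$ with the Griffiths property. If the $O(p)$ and $O(q)$ ferromagnets have fast samplers, then so does the $O(p+q)$ ferromagnet.
\end{theorem}

Let $N=p+q$ and write
\[
s_v=(\sigma_v\sin\alpha_v,\ \tau_v\cos\alpha_v),\qquad\sigma_v\in S^{p-1},\quad\tau_v\in S^{q-1},\quad\alpha_v\in[0,\pi/2].
\]
Under the uniform measure these three variables are independent, $\sigma_v$ and $\tau_v$ are uniform, and $\alpha_v$ has a law $\rho$ with density proportional to $\sin^{p-1}\alpha\,\cos^{q-1}\alpha$. For $r\in[0,1]^V$, let $J[r]$ denote the couplings $J_{uv}r_ur_v$. Under $\mu$, and given $\alpha$, the fields $\sigma$ and $\tau$ are independent ferromagnets with couplings $J[\sin\alpha]$ and $J[\cos\alpha]$. The density of $\alpha$ with respect to $\rho^V$ is proportional to
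\[
W(\alpha)=Z_p(J[\sin\alpha])\,Z_q(J[\cos\alpha]).
\]

Let $k=\lceil\pi\Lambda\rceil$, and divide $[0,\pi/2]$ into intervals $I_0,\dots,I_{k-1}$ of length $h=\pi/(2k)$. Note that $\Lambda h\le\frac12$. Let $\xi_v$ be the index of the interval containing $\alpha_v$, and let $\nu$ be the law of $\xi$ under $\mu$. It is a positive distribution on the grid $X=\{0,\dots,k-1\}^V$, which we order coordinatewise. Points of $X$ are adjacent if they differ by 1 in one coordinate and agree in the others. The edge joining them has \emph{capacity} $\operatorname{cap}(\xi,\xi')=\min\{\nu(\xi),\nu(\xi')\}$. For $A\subseteq X$, let $\partial A$ be the total capacity of the edges leaving~$A$.

The idea of the first lemma is due to Dunlop~\cite{Dun} and to Kunz, Pfister and Vuillermot~\cite{KPV}. See also Campbell and Chayes~\cite{CC}.

\begin{lemma}\label{lem:fkg}
$\nu(\xi\vee\xi')\,\nu(\xi\wedge\xi')\ge\nu(\xi)\,\nu(\xi')$ for all $\xi,\xi'\in X$.
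\end{lemma}
\begin{proof}
Put $G_u=\sum_wJ_{uw}r_w\,\sigma_u\cdot\sigma_w$, where $J$ is zero on non-edges. For $u\ne v$,
\[
\frac{\partial^2}{\partial r_u\partial r_v}\ln Z_p(J[r])=J_{uv}\,\Ex[\sigma_u\cdot\sigma_v]+\Cov(G_u,G_v)\ge0
\]
by~\eqref{eq:griffiths}, and the same holds for $Z_q$. Substituting $r=\sin\alpha$ multiplies this derivative by $\cos\alpha_u\cos\alpha_v\ge0$. Substituting $r=\cos\alpha$ multiplies it by $\sin\alpha_u\sin\alpha_v\ge0$. So the mixed second derivatives of $\ln W$ are nonnegative, and $W(\alpha\vee\alpha')W(\alpha\wedge\alpha')\ge W(\alpha)W(\alpha')$.

Let $W_\xi$ be $W$ times the indicator of the cell $\prod_vI_{\xi_v}$. The map $\alpha\mapsto\xi$ preserves $\vee$ and $\wedge$, so
\[
W_{\xi\vee\xi'}(\alpha\vee\alpha')\,W_{\xi\wedge\xi'}(\alpha\wedge\alpha')\ge W_\xi(\alpha)\,W_{\xi'}(\alpha').
\]
By the four functions theorem for product measures~\cite[Thm~2.1]{KR}, the same inequality holds for the integrals of these four functions with respect to $\rho^V$.
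\end{proof}

The next lemma is the heart of the reduction. Its first step is a device of Newman~\cite{New}.

\begin{lemma}\label{lem:iso}
Every increasing set $A\subseteq X$ satisfies $\nu(A)(1-\nu(A))\le8nk^2\,\partial A$.
\end{lemma}
\begin{proof}
Let $L(\xi)=\sum_v\xi_v$. An upward step in the grid raises $L$ by 1 and raises $\one_A$ by at most~1, so $L-\one_A$ is increasing. By Lemma~\ref{lem:fkg} and the FKG inequality~\cite{FKG}, we have $\Cov(\one_A,L-\one_A)\ge0$. That is,
\[
\nu(A)(1-\nu(A))\le\Cov(\one_A,L).
\]

Now regard $\one_A$ and $L$ as functions of $s\sim\mu$. For $R\in SO(N)$, let $Rs$ be the result of rotating every spin by $R$. This operation preserves $\mu$. If $R$ is uniformly random then each $Rs_v$ is uniform on the sphere, whatever $s$ may be. Since $L$ is a sum of functions of single spins, the average of $L(Rs)$ over $R$ does not depend on $s$, and so it equals $\Ex L$. Therefore
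\begin{align*}
\Cov(\one_A,L)&=\Ex\big[\one_A(s)L(s)\big]-\Ex\big[\one_A(s)L(Rs)\big]\\
&=\Ex\big[\big(\one_A(s)-\one_A(R^{-1}s)\big)L(s)\big]\ \le\ nk\,\sup_R\mu\{\one_A(s)\ne\one_A(Rs)\}.
\end{align*}

Fix $R$. It is a product of rotations in orthogonal planes through angles at most $\pi$. Hence $R=Q^{2k}$, where $Q\in SO(N)$ moves each point of the sphere through an angle at most $h$. By invariance of~$\mu$,
\[
\mu\{\one_A(s)\ne\one_A(Rs)\}\le2k\,\mu\{\one_A(s)\ne\one_A(Qs)\}.
\]
It remains to bound the last probability by $4\,\partial A$.

Number the vertices $1,\dots,n$, and let $s^{(i)}$ be obtained from $s$ by applying $Q$ to the first $i$ spins. The map $s\mapsto s^{(i)}$ preserves the uniform measure and changes $H$ by at most $\Lambda h\le\frac12$. So the law of $s^{(i)}$ has density at most $e^{1/2}<2$ with respect to $\mu$. The angle $\alpha_v$ is the geodesic distance from $s_v$ to the subsphere $\{0\}\times S^{q-1}$, so $Q$ changes it by at most $h$. Thus $\xi(s^{(i-1)})$ and $\xi(s^{(i)})$ are either equal or adjacent in direction~$i$.

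If $\one_A(s)\ne\one_A(Qs)$, then one of these $n$ steps crosses an edge that leaves $A$. A given edge $\{\xi,\xi'\}$ can be crossed at only one step, and in one of two directions. Each such crossing has probability at most $2\min\{\nu(\xi),\nu(\xi')\}$, by the density bounds for $s^{(i-1)}$ and $s^{(i)}$. Summing over the edges that leave $A$ gives the bound $4\,\partial A$.
\end{proof}

To pass from increasing sets to all functions, we use the known fact that a monotone chain has an increasing second eigenfunction (see Nacu~\cite{Nacu}).

\begin{lemma}\label{lem:poincare}
For every $g:X\to\reals$,
\[
\Var_\nu g\le2^{11}n^4k^6\sum_{\{\xi,\xi'\}}\operatorname{cap}(\xi,\xi')\,\big(g(\xi)-g(\xi')\big)^2,
\]
where the sum is over the edges of the grid.
\end{lemma}
\begin{proof}
Consider the following chain $P$ on $X$. Choose $v\in V$ and $j\in\{0,\dots,k-2\}$ uniformly. If $\xi_v\in\{j,j+1\}$, resample $\xi_v$ from $\nu$, conditioned on the other coordinates and on lying in $\{j,j+1\}$. Otherwise do nothing. As an average of conditional expectations, $P$ is reversible and has nonnegative eigenvalues. The flow across an edge is
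\[
\nu(\xi)P(\xi,\xi')=\frac1{n(k-1)}\cdot\frac{\nu(\xi)\nu(\xi')}{\nu(\xi)+\nu(\xi')},
\]
which lies between $\operatorname{cap}(\xi,\xi')/(2nk)$ and $\operatorname{cap}(\xi,\xi')$. So it suffices to show that the second eigenvalue $\lambda$ satisfies $1-\lambda\ge(2^{11}n^4k^6)^{-1}$. We may assume $\lambda>0$.

Suppose $\xi\le\xi'$, and update both with the same $v$ and $j$. If both are resampled, then Lemma~\ref{lem:fkg} shows that $\xi'$ is at least as likely as $\xi$ to receive $j+1$, so the updates can be coupled to preserve the order. In all other cases the order is preserved automatically. Hence $P$ maps increasing functions to increasing functions.

Increasing functions span $\reals^X$, so some increasing function $f$ of mean zero has a nonzero projection $f_\lambda$ onto the $\lambda$-eigenspace. Then $\lambda^{-t}P^tf\to f_\lambda$ as $t\to\infty$, and so $f_\lambda$ is increasing.

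The proof of the conductance bound of Sinclair and Jerrum~\cite{SJ} produces a threshold set $A=\{f_\lambda>a\}$, with $0<\nu(A)<1$, for which the flow out of $A$ is at most $\sqrt{2(1-\lambda)}\,\min\{\nu(A),1-\nu(A)\}$. This set is increasing, so by Lemma~\ref{lem:iso},
\[
\frac{\partial A}{2nk}\le\sqrt{2(1-\lambda)}\cdot2\nu(A)(1-\nu(A))\le\sqrt{2(1-\lambda)}\cdot16nk^2\,\partial A .
\]
Since $\partial A>0$, the bound on $1-\lambda$ follows.
\end{proof}

We cannot run $P$, as we cannot evaluate $\nu$. We use instead a comparable chain that needs only the two given samplers.

\begin{proof}[Proof of Theorem~\ref{thm:split}]
Let $\hat H(\xi,\sigma,\tau)$ be the value of $H$ when each $\alpha_v$ is the midpoint of $I_{\xi_v}$. Rounding to midpoints moves each spin by at most $h/2$, so $|H-\hat H|\le\Lambda h\le\frac12$. Define
\[
\hat w(\xi,\sigma,\tau)=e^{\hat H(\xi,\sigma,\tau)}\prod_v\rho(I_{\xi_v}),\qquad
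\hat Z=\sum_\xi\int\hat w\,d\sigma\,d\tau,\qquad
\hat\nu(\xi)=\frac1{\hat Z}\int\hat w\,d\sigma\,d\tau .
\]
Then $e^{-1}\le\hat\nu/\nu\le e$. So Lemma~\ref{lem:poincare} holds for $\hat\nu$ and its capacities, with an extra factor $e^2$. Under $\hat w$, and given $\xi$, the fields $\sigma$ and $\tau$ are independent $O(p)$ and $O(q)$ ferromagnets whose couplings are at most $J$. Suppose for the moment that we can sample them exactly.

Define a chain $\hat P$ on $X$ as follows. With probability $\frac12$ do nothing. Otherwise, draw $(\sigma,\tau)$ given $\xi$, and form $\xi'$ by adding a uniform sign $\pm1$ to a uniformly chosen coordinate. If $\xi'\in X$, move there with probability $\min\{1,\hat w(\xi',\sigma,\tau)/\hat w(\xi,\sigma,\tau)\}$. For adjacent states,
\[
\hat\nu(\xi)\hat P(\xi,\xi')=\frac1{4n\hat Z}\int\min\{\hat w(\xi,\sigma,\tau),\hat w(\xi',\sigma,\tau)\}\,d\sigma\,d\tau .
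\]
This is symmetric, so $\hat P$ is reversible with respect to $\hat\nu$. The move changes $\hat H$ by at most $\frac12$. Hence the ratio $\hat w(\xi',\sigma,\tau)/\hat w(\xi,\sigma,\tau)$ is always within a factor $e$ of $\hat\nu(\xi')/\hat\nu(\xi)$, and the flow is at least $\min\{\hat\nu(\xi),\hat\nu(\xi')\}/(4en)$. It follows that $\hat P$ has relaxation time $O(n^5k^6)$.

Each interval has $\rho(I_j)=\Omega(k^{-N})$, and $|\hat H|\le\Lambda$. So $\log\hat\nu(\xi)^{-1}=O(\Lambda+n\log k)$ for all $\xi$, and $\hat P$ mixes in polynomial time from any initial state.

Given $\xi\sim\hat\nu$, draw $(\sigma,\tau)$ once more, and draw each $\alpha_v$ independently from $\rho$ conditioned on $I_{\xi_v}$. The resulting configuration $s$ has density proportional to $e^{\hat H}$. Accept it with probability $e^{H-\hat H-1/2}\in[e^{-1},1]$. An accepted configuration has distribution $\mu$, and $O(\log\delta^{-1})$ attempts suffice.

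The whole procedure makes some number $T$ of calls to the two samplers, where $T$ is polynomial in $n$, $\Lambda$ and $\log\delta^{-1}$. Running each call with tolerance $\delta/(2T)$, in place of exact sampling, adds at most $\delta/2$ to the error.
\end{proof}

\section{Positive results for approximate computation}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:sampler}]
The case $N=2$ is part of Theorem~\ref{thm:base}. For $N=3$ and $N=4$, combine that theorem with Theorem~\ref{thm:split}, taking $(p,q)=(1,2)$ and $(p,q)=(2,2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:FPRAS}]
Let $r=\lceil\Lambda\rceil$, and let $\mu_i$ be the Gibbs distribution with couplings $iJ/r$. Since $Z_N(0)=1$,
\[
Z_N(J)=\prod_{i=0}^{r-1}\frac{Z_N((i+1)J/r)}{Z_N(iJ/r)}=\prod_{i=0}^{r-1}\Ex_{\mu_i}\big[e^{H/r}\big].
\]
The random variable $e^{H/r}$ lies in $[e^{-1},e]$. By Hoeffding's inequality, $O(r^2\varepsilon^{-2}\log 2r)$ samples from each $\mu_i$ determine all $r$ factors to relative error $\varepsilon/(2r)$, with probability at least $\frac78$. Take the samples from Theorem~\ref{thm:sampler}, with tolerances that sum to at most $\frac18$.
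\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:aniso}]
The sampler is given by Theorem~\ref{thm:base}. The preceding proof then applies, with $J$ and $J'$ scaled together.
\end{proof}

Taking $p=q=1$ in Theorem~\ref{thm:split} gives a second sampler for the isotropic XY model. That argument depends on rotational symmetry, so it does not give Theorem~\ref{thm:aniso}.

\subsection{External fields}\label{sec:fields}

Suppose we add a term $\sum_vb_v\,s_v\cdot\mathbf e$ to $H$ in~\eqref{eq:Z}, where $\mathbf e$ is a unit vector and all $b_v\ge0$. Join a new vertex $o$ to each $v$ by an edge with coupling $b_v$. By rotational symmetry, the enlarged model without a field has the same partition function as the original model with the field. To sample, draw a configuration of the enlarged model and apply a rotation, depending only on $s_o$, that takes $s_o$ to $\mathbf e$. So Theorems~\ref{thm:FPRAS} and~\ref{thm:sampler} hold with such fields, with $\sum_vb_v$ added to $\Lambda$.

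\subsection{More components}\label{sec:more}

Only the second inequality in~\eqref{eq:griffiths} limits us to $N\le4$. It has long been conjectured for every number of components, but we know of no proof beyond two. If it holds for three components, then Theorem~\ref{thm:split} extends our results to $N=5$ and $N=6$. If it holds in general, they extend by induction to every fixed~$N$. We leave these cases open.

\end{document}
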